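\documentclass[11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbf E}
\newcommand{\PP}{\mathbf P}
\newcommand{\cN}{\mathcal N}
\newcommand{\cF}{\mathcal F}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}

\title{The Jamming Constant of High-Dimensional\\ Lattice Packings and Codes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
By proving a Poincar\'e inequality for the parking process, we determine its jamming constant on a class of high-dimensional geometric graphs that are far from being locally tree-like. If each vertex excludes $D$ vertices, the jamming constant is $(\log D+o(1))/D$, which is the value predicted by a uniform random graph of the same degree. The result applies to the random sequential adsorption of cubes and of all $\ell_p$ balls on $\Z^d$, as $d\to\infty$. Cubes of side $m$ cover a fraction asymptotic to $d\log(2m-1)\,(m/(2m-1))^d$ of the lattice, so the lattice form of Pal\'asti's conjecture fails by an exponential factor for every $m\ge2$. We also find the size of the random greedy code with linear minimum distance (odd, in the binary case): it is $\log D+o(1)$ times the Gilbert--Varshamov bound.
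\end{abstract}

\section{Introduction}

Visit the vertices of a finite graph $G$ in uniformly random order, and activate each vertex that has no active neighbor at the time of its visit. This is the parking process on $G$, also known as the random greedy algorithm or as random sequential adsorption. It ends with a maximal independent set, the jamming limit. The expected density $J(G)$ of this set is the jamming constant.

Two lines of work lead to our question. The first concerns sparse random graphs. Wormald \cite{Wor} computed the jamming constant of random regular graphs. Bermolen, Jonckheere and Moyal \cite{BJM}, and Brightwell, Janson and Luczak \cite{BJL}, did so for general degree distributions. These results extend to other locally tree-like graphs \cite{GG,KMMS}. In \cite{BJM} the uniform random graph is put forward as a first approximation to spatial graphs with the same degrees, whose jamming constants could not be computed. A refined approximation is studied in \cite{DLM}.

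The second line concerns the spatial models themselves \cite{Eva,Pen}. They are solved on the line \cite{Ren}. Pal\'asti \cite{Pal} conjectured in 1960 that aligned cubes in dimension $d$ cover the $d$th power of the fraction covered in dimension one. The conjecture and its lattice version have been tested numerically many times \cite{BS70,BS82,BHM}. The observed coverage is slightly larger than predicted, by about $0.5\%$ in the continuous plane, and both planar versions are recorded as open in \cite{KMMS}. The behavior in high dimension has been extrapolated from simulations, for spheres in \cite{ZT} and for Hamming balls in \cite{IS}. Other constructions give independent sets of density of order $(\log D)/D$ in such graphs, where $D$ is the degree \cite{JV,KLT,CJMS}. They say nothing about where the parking process stops. The independence number does not answer this either: cubes tile the lattice, so independent sets of exponentially larger density exist.

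In this paper we show that the approximation of \cite{BJM} becomes exact in high dimension, all the way to saturation. For cubes and $\ell_p$ balls on $\Z^d$, and for Hamming balls, we prove that
\[
D\,J(G)=\log D+o(1),
\]
where $D$ is the size of a closed neighborhood, which is exponential in $d$. In particular the lattice form of Pal\'asti's conjecture is false in all large dimensions. To our knowledge, not even the exponential order of these jamming constants was known. Our results are confined to discrete spaces and large $d$. We do not settle Pal\'asti's conjecture in the continuum, nor in any given small dimension.

The main difficulty is the length of the process. It lasts for a time of order $D$, during which the usual differential equation method lets errors grow by a power of $D$. This far exceeds the available precision, since two neighborhoods can overlap in a constant proportion. We therefore do not follow errors in time. An exact commutation relation for the generator gives a Poincar\'e inequality, in the spirit of Bakry and \'Emery \cite{BE}. At each time it shows afresh that all degrees are close to their common mean, and the mean is identified afterwards. This carries the process until the degrees have dropped to a small power of $D$.

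For the last stage we compare the process with its version on the universal cover, using the backward exploration of \cite{NO,YYI}. Keevash \cite{Kee} uses this scheme of freezing the graph, passing to an independent cover and bounding collisions to analyze random greedy matchings in hypergraphs with few short cycles. He reports that an OpenAI manuscript treats triangle removal in the same way. He controls the equations on the cover by an $L^q$ stability assumption. We control them by truncating them and applying the Poincar\'e inequality to their solution.

Section~\ref{sec:construct} introduces the graphs and the Markov process. Section~\ref{sec:gen} contains the identities satisfied by its generator. Section~\ref{sec:main} states the main theorem and applies it to particular graphs. The theorem is proved in Section~\ref{sec:proof}, and its assumptions are checked for our examples in the appendix.

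\paragraph{Notation}
\begin{itemize}
\item Logarithms are natural. Asymptotic notation refers to $d\to\infty$, and inequalities are claimed for large $d$ only. Implicit constants never depend on $d$, on vertices or on times.
\item $\lambda_{\min}(H)$ is the least eigenvalue of a symmetric matrix $H$, taken to be $0$ for the empty matrix.
\item $\E[Y;A]$ stands for $\E[Y\one_A]$, and $x^+=\max\{x,0\}$.
\end{itemize}

\section{The graphs and their Markov representation}\label{sec:construct}

Let $G$ be a finite vertex-transitive graph with vertex set $V$, and let $N=|V|$. Write $B(x)$ for the set formed by $x$ and its neighbors, $D=|B(x)|$, and $B(A)=\bigcup_{x\in A}B(x)$. A \emph{walk} is a sequence $z_0,\dots,z_k$ with $z_{i+1}\in B(z_i)$. Define
\[
P(x,y)=\frac{\one\{y\in B(x)\}}{D},\qquad p_j=\max_{x,y}P^j(x,y),\qquad \omega(x,y)=\frac{|B(x)\cap B(y)|}{D}.
\]
The sequence $p_j$ is non-increasing, and $Np_j=\tr P^j$ for even $j$.

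\begin{example}[Lattice packings]\label{ex:lattice}
Fix $p\in[1,\infty)$ and $r>0$, or $p=\infty$ and an integer $r\ge1$. Join distinct $x,y\in\Z^d$ when $\|x-y\|_p\le r\,d^{1/p}$. Independent sets are packings of $\ell_p$ balls with centers in $\Z^d$. For $p=\infty$ and $r=m-1$ they are packings of cubes made of $m^d$ sites. The jamming constant of this infinite graph is the probability that the origin becomes active. The appendix reduces it to that of a finite torus.
\end{example}

\begin{example}[Codes]\label{ex:code}
Fix $q\ge2$ and $0<\delta<1-1/q$, and let $r=r(d)$ be integers with $r/d\to\delta$. Join distinct words of $(\Z/q\Z)^d$ when their Hamming distance is at most $r$. The jamming limit is the code of minimum distance at least $r+1$ produced by Gilbert's greedy algorithm in random order.
\end{example}

Give each vertex an independent Poisson clock of rate $1/D$, and let $(\cF_t)$ be the filtration of the clocks. The state $X_t$ is the set of \emph{active} vertices, with $X_0=\emptyset$. The set of \emph{unexplored} vertices is $U_t=U(X_t)$, where $U(X)=V\setminus B(X)$. An unexplored vertex becomes active when its clock rings. Thus $X_\infty$ is the jamming limit of $G$. More generally, $X_t$ is the jamming limit of the subgraph induced by the vertices whose clocks have rung by time $t$.

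An unexplored vertex $x$ leaves $U_t$ at rate
\[
g_t(x)=|U_t\cap B(x)|/D .
\]
We will see that this rate is typically close to $1/(1+t)$. Accordingly we set
\[
D_t=\frac{D}{1+t},\qquad \|f\|_{k,t}=\Bigl(\frac1{D_t}\sum_{y\in U_t}|f(y)|^k\Bigr)^{1/k}\quad(k=1,2).
\]

\section{Generator and gradient decomposition}\label{sec:gen}

For $y\in U(X)$ let $\nabla_yF(X)=F(X\cup\{y\})-F(X)$. The generator of $(X_t)$ is
\[
\mathcal QF(X)=\frac1D\sum_{y\in U(X)}\nabla_yF(X).
\]
Fix a time $t$ and a function $\Phi$ of the state. For $u\le t$ put
\[
\Phi_u(X)=\E[\Phi(X_t)\mid X_u=X],\qquad \psi_u(x)=\one\{x\in U_u\}\,\nabla_x\Phi_u(X_u).
\]
Computing the quadratic variation of the martingale $\Phi_u(X_u)$ gives
\begin{equation}\label{eq:var}
\Var\Phi(X_t)=\int_0^t\E\|\psi_u\|_{2,u}^2\,\frac{du}{1+u}.
\end{equation}
We say that a process $Z_u$ has \emph{drift} $b_u$ if $Z_u-\int_0^ub_v\,dv$ is a martingale.

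\begin{lemma}\label{lem:drift}
The process $\psi_u(x)$ has drift $P\psi_u(x)-g_u(x)\psi_u(x)$. The drift of $\sum_x\psi_u(x)^2$ is at least
\[
2\sum_x\psi_u(x)P\psi_u(x)-\sum_xg_u(x)\psi_u(x)^2 .
\]
\end{lemma}

\begin{proof}
Write $Y_u(x)=\nabla_x\Phi_u$ and $U=U(X)$. Apply $\nabla_x$ to the equation $\partial_u\Phi_u=-\mathcal Q\Phi_u$. We have $U(X\cup\{x\})=U\setminus B(x)$, and $\nabla_x\nabla_y=\nabla_y\nabla_x$ for $y\in U\setminus B(x)$. Hence
\[
\partial_uY_u(x)+\frac1D\sum_{y\in U\setminus B(x)}\nabla_yY_u(x)=\frac1D\sum_{y\in U\cap B(x)}Y_u(y).
\]
The remaining activations are those in $B(x)$. They occur at rate $g_u(x)$ and send $\psi_u(x)$ to $0$. This proves the first claim. For the second, an activation at $y\notin B(x)$ changes $Y_u(x)^2$ by at least $2Y_u(x)\nabla_yY_u(x)$.
\end{proof}

\section{Main results and consequences}\label{sec:main}

\subsection{Mean-field limit}

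Consider a sequence $G=G_d$ of finite vertex-transitive graphs. We assume the following for some constant $c\in(0,1)$.
\begin{itemize}
\item[(A1)] $e^{cd}\le D\le e^{d/c}$ and $N\le e^{d^3}$.
\item[(A2)] $\omega(x,y)\le1-c$ whenever $x\ne y$. Moreover, for every $a>0$ there is $b>0$ such that $|\{y:\omega(x,y)>e^{-bd}\}|\le e^{ad}$ for large $d$.
\item[(A3)] One of the following holds:
\begin{itemize}
\item[(i)] $p_j\le D^{-13}$ for some fixed $j$;
\item[(ii)] $\lambda_{\min}(P)\ge-o(1)$, and $\tr P^{2j}\le c^{-1}\exp(c^{-1}d\,e^{-cj})$ for all $j\ge1$.
\end{itemize}
\end{itemize}

\begin{theorem}\label{thm:main}
Under \textup{(A1)--(A3)}, for all large $d$,
\[
\sup_{t\in[0,\infty]}\E\left|\frac DN|X_t|-\log\bigl(1+D(1-e^{-t/D})\bigr)\right|\le e^{-\sqrt d/4}.
\]
In particular $D\,J(G)=\log D+o(1)$.
\end{theorem}

\begin{remark}
Assumption (A3) is a stability condition. Heuristically, small relative deviations $f$ of the degrees obey $\dot f=-Pf$ in the time variable $\log(1+t)$; compare \cite{Kee}. An eigenvalue $-\lambda$ then amplifies them by $D^\lambda$. Under (ii) there is almost no amplification. Under (i) the walk spreads the noise so widely that the amplification does no harm.
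\end{remark}

\subsection{Connection with the configuration model}

At time $t$, each vertex has rung independently with probability $1-e^{-t/D}$. These vertices induce a graph of mean degree about $\rho=D(1-e^{-t/D})$. For $\rho$ bounded away from $0$, Theorem~\ref{thm:main} says that its jamming constant is asymptotic to $\log(1+\rho)/\rho$. This is the constant found in \cite{BJM} for the uniform random graph with Poisson degrees of mean $\rho$. The agreement holds for all such $\rho$, from bounded values up to $\rho=D$.

\subsection{Jamming constants of particular graphs}

The corollaries below follow from Theorem~\ref{thm:main} and the appendix.

\paragraph{Lattice packings}

\begin{coro}\label{cor:lattice}
Every graph of Example~\ref{ex:lattice} has jamming constant $(\log D+o(1))/D$.
\end{coro}

Let $\vartheta_m(d)$ be the fraction of $\Z^d$ covered at saturation by cubes of side $m\ge2$. The lattice form of Pal\'asti's conjecture is $\vartheta_m(d)=\vartheta_m(1)^d$.

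\begin{coro}
For every $m\ge2$,
\[
\vartheta_m(d)=\bigl(d\log(2m-1)+o(1)\bigr)\Bigl(\frac m{2m-1}\Bigr)^d,
\]
and $\vartheta_m(d)/\vartheta_m(1)^d$ tends to $0$ exponentially fast.
\end{coro}

\begin{proof}
Here $D=(2m-1)^d$ and $\vartheta_m(d)=m^dJ(G)$. In dimension one, every gap of the jamming limit has length at most $m-1$, and a positive proportion of the gaps have length $0$. Hence $\vartheta_m(1)>m/(2m-1)$.
\end{proof}

Table~\ref{tab} compares the two rates. In high dimension the product rule overestimates the coverage, whereas the numerical evidence in low dimension has it slightly too small.

\begin{table}[h]
\centering
\begin{tabular}{ccc}
\hline
Side $m$ & Pal\'asti's rate $\vartheta_m(1)$ & True rate $\lim_d\vartheta_m(d)^{1/d}$\\
\hline
$2$ & $1-e^{-2}\approx0.8647$ & $2/3$\\
$3$ & $0.8237$ & $3/5$\\
$4$ & $0.8039$ & $4/7$\\
$m\to\infty$ & $0.7476$ & $1/2$\\
\hline
\end{tabular}
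\caption{Coverage per dimension for cubes on $\Z^d$; see \cite{Eva} for the one-dimensional values. In the last entry $d\to\infty$ before $m\to\infty$. The continuum corresponds to the opposite order.}
\label{tab}
\end{table}

\paragraph{Random greedy codes}

\begin{coro}\label{cor:code}
Consider Example~\ref{ex:code}. If $q=2$, assume that $r$ is even, or that the binary entropy of $\delta$ is less than $1/13$. Then
\[
\E\left|\frac{|X_\infty|}{q^d/D}-\log D\right|\longrightarrow0 .
\]
\end{coro}

The quantity $q^d/D$ is the Gilbert--Varshamov bound. The random greedy code therefore exceeds it by a factor linear in $d$, like the codes of \cite{JV}, and has exactly the Gilbert--Varshamov rate. For $q=2$ and odd $r$, the parity function has eigenvalue close to $-(1-2\delta)$. We do not know the answer in that case when $\delta$ is large.

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

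We first define regularity conditions, and show that they imply concentration. We then show that concentration restores them, which controls the process up to a time $T$. The last three subsections deal with what happens after $T$.

\subsection{Parameters and regularity conditions}

By (A2) with $a=c/2$, we have $DP^3(x,y)=\sum_zP(x,z)\omega(z,y)\le e^{-bd}+e^{-cd/2}$. After decreasing $c$ we may assume that $Dp_3\le e^{-cd}$. Set $\Delta=\exp(c^2d/100)$ and $\kappa=c^3/10^4$, and define $T$ by $D_T=\Delta$. Since $p_3\ge1/N$,
\begin{equation}\label{eq:param}
Dp_3\le\Delta^{-100},\qquad \min\{D,N/D\}\ge\Delta^{100},\qquad (1+T)^{c/2}\ge\Delta^{49},\qquad D^{5\kappa}\le\Delta^{1/20}.
\end{equation}
We also use
\[
\theta=e^{-\sqrt d},\qquad\eta=\theta^{1/2},\qquad\gamma=\theta^{1/3},\qquad n=\lfloor\theta^{-1/10}\rfloor .
\]
A probability is \emph{negligible} if it is at most $\exp(-n^{1/3})$.

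Let $\cN(x)=\{y:\omega(x,y)>\theta\}$. By (A2) its size $\nu$ is $e^{o(d)}$. Call $x$ and $y$ \emph{separated} if $\cN(x)\cap\cN(y)=\emptyset$. Each vertex is separated from all but at most $\nu^2$ vertices. An activation in $\cN(x)$ can remove much of $B(x)$ at once, so we introduce quantities that ignore such activations:
\[
U^x_t=V\setminus B(X_t\setminus\cN(x)),\qquad h_t(x)=\frac{|U_t^x\cap B(x)|}D,\qquad \bar h_t=\E h_t(x).
\]
The set $U^x_t$ decreases with $t$ and contains $U_t$. It equals $U_t$ if $X_t\cap\cN(x)=\emptyset$. By transitivity $\bar h_t$ does not depend on $x$.

Given times $u_1,\dots,u_{k-1}$, let
\[
W^x_k(y,z)=\frac{|\{\text{walks }y=z_0,\dots,z_k=z\text{ with }z_i\in U^x_{u_i}\text{ for }0<i<k\}|}{D_{u_1}\cdots D_{u_{k-1}}}.
\]
We suppress the times from the notation. Fix integers $i\ge1$ and $j\ge3$, independent of $d$, such that $\beta=\Delta^{1/4}(Dp_j+\Delta^{-i})$ satisfies
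\begin{equation}\label{eq:beta}
\beta\le D^{-11}\ \text{ in case (i)},\qquad \beta\le\Delta^{1/2}D/N\ \text{ in case (ii)}.
\end{equation}
This is possible in case (ii) because $N=D\tr P^2=e^{O(d)}$ and $Np_j\le\Delta^{1/5}$ for a large even $j$. In both cases $\beta\le\Delta^{-20}$. Put $K=i^2j$.

Choose a grid $0=t_0<\dots<t_M=T$ with $1+t_{l+1}\le(1+d^{-2})(1+t_l)$ and $M=O(d^3)$. Let $H_t$ be the matrix $(1+t)P$ restricted to $U_t$. The \emph{regularity conditions} at a grid time $t$ are the following, for all $x,y,z$.
\begin{itemize}
\item[(R1)] $|U^x_t\cap B(y)\cap B(z)|\le(1+d^{-2})\,\omega(y,z)D_t+n\nu^2$.
\item[(R2)] $W_3^x(y,z)\le\Delta^{-1/2}$ and $W_K^x(y,z)\le\beta$, for all choices of grid times $u_1,u_2,\ldots\le t$.
\item[(R3)] In case (ii) only, $\lambda_{\min}(H_t)\ge-\kappa$.
\end{itemize}
They hold at time $0$. Let $\tau$ be the first grid time at which one of them fails, or $\infty$ if there is none. The sets involved only shrink, and passing to a principal submatrix cannot decrease a negative least eigenvalue. Using the preceding grid time, we obtain for all times $t,u_1,u_2,\ldots\le\min\{\tau,T\}$:
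\begin{gather}
|U^x_t\cap B(y)\cap B(z)|\le\bigl((1+3d^{-2})\omega(y,z)+\theta\bigr)D_t,\label{eq:lens}\\
|U_t^x\cap B(y)|\le(1+4d^{-2})D_t\le2D_t,\label{eq:deg}\\
W^x_k\le2^k\Delta^{-1/2}\quad(k\ge3),\qquad W_k^x\le2^k\beta\quad(k\ge K).\label{eq:walk}
\end{gather}
In case (ii) we also have $\lambda_{\min}(H_t)\ge-2\kappa$. In \eqref{eq:walk}, each additional step costs a factor at most $2$ by \eqref{eq:deg}.

\subsection{Concentration}

\begin{prop}\label{prop:poincare}
For $t\le T$ and every function $\Phi$ of the state with values in $[0,1]$,
\[
\Var\Phi(X_t)\le\Delta^{1/10}\,\E\Bigl[\|\nabla\Phi(X_t)\|_{2,t}^2+D^{-3}\|\nabla\Phi(X_t)\|_{1,t}^2\,;\,\tau\ge t\Bigr]+3N^2\,\PP[\tau<t].
\]
\end{prop}

\begin{proof}
Let $S=\min\{\tau,t\}$. We claim that for $u\le t$,
\begin{equation}\label{eq:back}
\E\bigl[\|\psi_u\|^2_{2,u};u<\tau\bigr]\le\Delta^{1/20}\,\E\bigl[\|\psi_S\|_{2,S}^2+D^{-3}\|\psi_S\|_{1,S}^2\bigr].
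\end{equation}
The proposition then follows from \eqref{eq:var}. Indeed $\log(1+t)=O(d)$, and $\psi_S=\nabla\Phi(X_t)$ on $\{\tau\ge t\}$. On $\{\tau<t\}$ we use $|\psi|\le1$, both on the right of \eqref{eq:back} and for the times $u\ge\tau$ in \eqref{eq:var}.

\emph{Case (ii).} By Lemma~\ref{lem:drift}, before time $S$ the drift of $\sum_x\psi_u(x)^2$ is at least $-\frac{1+5\kappa}{1+u}\sum_x\psi_u(x)^2$. So $(1+u)^{5\kappa}\|\psi_u\|_{2,u}^2$, stopped at $S$, is a submartingale. With \eqref{eq:param} this gives \eqref{eq:back}.

\emph{Case (i).} Write $\E_u$ for expectation given $\cF_u$, and work on $\{u<\tau\}$. Set
\[
\xi_{u,v}(x)=\one\{x\in U_v\}\exp\int_u^vg_w(x)\,dw .
\]
This is a martingale in $v$ that starts from a value at most $1$. By \eqref{eq:deg},
\begin{equation}\label{eq:xi}
\xi_{u,v}\le2\,\frac{1+v}{1+u}\,\one_{U_v}\qquad(u\le v\le S).
\end{equation}
By Lemma~\ref{lem:drift}, $\xi_{u,v}\psi_v$ has drift $\xi_{u,v}P\psi_v$. With $f_v=(1+v)P|\psi_v|$, optional stopping gives the pointwise bound
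\begin{equation}\label{eq:FK}
|\psi_u|\le\E_u\Bigl[\xi_{u,S}|\psi_S|+\int_u^S\xi_{u,v}f_v\,\frac{dv}{1+v}\Bigr].
\end{equation}
Let $L_vf=(1+v)P(\one_{U_v}f)$. Applying $(1+u)P$ to \eqref{eq:FK} and using \eqref{eq:xi}, we get
\[
f_u\le2\,\E_u\Bigl[L_S|\psi_S|+\int_u^SL_vf_v\,\frac{dv}{1+v}\Bigr].
\]
Iterate this inequality. The remainder after $k$ steps is at most $D(4\log D)^k/k!$, which tends to $0$. Hence $f_u\le\E_u\Gamma_u$, where
\[
\Gamma_u=\sum_{k\ge0}2^{k+1}\int_{u<v_1<\dots<v_k<S}L_{v_1}\cdots L_{v_k}L_S|\psi_S|\ \prod_{i=1}^k\frac{dv_i}{1+v_i}.
\]
For $u,v\le S$, the bound \eqref{eq:deg} gives $\|L_vf\|_{1,u}\le2\|f\|_{1,v}$ and $\|L_vf\|_{2,u}\le2\|f\|_{2,v}$. If $k+1\ge K$, then \eqref{eq:walk} shows that the function $L_{v_1}\cdots L_S|\psi_S|$ is at most $2^{k+1}\beta\|\psi_S\|_{1,S}$ everywhere. Its norm $\|\cdot\|_{2,u}$ is then at most $2^{k+1}\sqrt\beta\,\|\psi_S\|_{1,S}$. Summing over $k$,
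\[
\|\Gamma_u\|_{2,u}\le d^{O(1)}\|\psi_S\|_{2,S}+4D^4\sqrt\beta\,\|\psi_S\|_{1,S}.
\]
The weights in \eqref{eq:FK} have total expectation at most $1+\log D$. Apply the Cauchy--Schwarz inequality there, sum over the vertices, and use \eqref{eq:xi} and $f_v^2\le\E_v\Gamma_v^2$. This yields
\[
\|\psi_u\|_{2,u}^2\le2(1+\log D)\,\E_u\Bigl[\|\psi_S\|_{2,S}^2+\int_u^S\|\Gamma_v\|_{2,v}^2\frac{dv}{1+v}\Bigr].
\]
Since $D^8\beta\le D^{-3}$, we obtain \eqref{eq:back}.
\end{proof}

We deduce tail bounds by the usual iteration over level sets \cite{GM}.

\begin{prop}\label{prop:conc}
Let $t\le T$. Suppose that on $\{\tau\ge t\}$,
\[
\max_{y\in U_t}|\nabla_yF(X_t)|\le d^2\theta,\qquad\|\nabla F(X_t)\|_{2,t}^2\le\Delta^{-1/3},\qquad\|\nabla F(X_t)\|_{1,t}\le D .
\]
If $\mu$ is a median of $F(X_t)$, then
\[
\PP\bigl[|F(X_t)-\mu|>\eta/10\bigr]\le2^{1-n}+24N^2\,\PP[\tau<t].
\]
\end{prop}

\begin{proof}
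Put $\epsilon=d^2\theta$ and $b_k=\PP[F(X_t)\ge\mu+k\epsilon]$. For $k\ge1$ let $\Phi=\min\{1,(F-\mu-k\epsilon)^+/\epsilon\}$. Then $\Var\Phi(X_t)\ge b_{k+1}/2$. On $\{\tau\ge t\}$ we have
\[
|\nabla\Phi|\le\epsilon^{-1}|\nabla F|\,\one\{F\ge\mu+(k-1)\epsilon\}.
\]
Since $\epsilon^{-2}\Delta^{1/10}(\Delta^{-1/3}+D^{-1})\le1/4$, Proposition~\ref{prop:poincare} gives $b_{k+1}\le b_{k-1}/2+6N^2\PP[\tau<t]$. Hence $b_{2n}\le2^{-n}+12N^2\PP[\tau<t]$. Now use $2n\epsilon\le\eta/10$, and repeat the argument for $-F$.
\end{proof}

\subsection{The process up to time $T$}

\begin{lemma}\label{lem:avoid}
Let $Z\subset V$ be deterministic, with $|Z|\le\Delta^{1/2}$. Let the sets $(A_u)_{u\le T}$ and the number $I$ be determined by the clocks in $Z$. Consider the event that no vertex of $A_u\setminus Z$ is activated at time $u$ for any $u\le T$, while $D^{-1}\int_0^T|U_u\cap A_u|\,du\ge I$. Given the clocks in $Z$, this event has probability at most $\exp(-I+\Delta^{-1/2})$.
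\end{lemma}

\begin{proof}
Given the clocks in $Z$, the other clocks are still independent Poisson processes. The indicator that no such activation has occurred by time $t$, multiplied by $\exp(D^{-1}\int_0^t|U_u\cap A_u\setminus Z|\,du)$, is then a martingale of mean $1$. Finally $|Z|T/D\le\Delta^{-1/2}$.
\end{proof}

For $0\le l<M$, let $\Omega_l$ be the event that $\tau\ge t_{l+1}$ and that
\begin{equation}\label{eq:h}
|h_t(x)-\bar h_t|\le\frac\eta{1+t}\quad\text{for all }x
\end{equation}
holds at all times $t\le t_{l+1}$.

\begin{prop}\label{prop:first}
For every $l<M$, the complement of $\Omega_l$ has negligible probability. Moreover, let $t,u_1,\dots,u_k\le t_{l+1}$ with $1\le k\le n$, let $x\in V$, and let $z_1,\dots,z_k$ be pairwise separated. Then $|(1+t)\bar h_t-1|\le5\gamma$ and
\begin{align}
\PP\bigl[z_i\in U^x_{u_i}\text{ for all }i,\ \Omega_l\bigr]&\le\prod_{i=1}^k\frac{1+4\gamma}{1+u_i},\label{eq:upper}\\
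\PP\bigl[z_i\in U_t\text{ for all }i\bigr]&\ge\Bigl(\frac{1-4\gamma}{1+t}\Bigr)^k-\PP[\Omega_l^c].\label{eq:lower}
\end{align}
\end{prop}

\begin{proof}
We argue by induction on $l$. The induction hypothesis is that
\[
\pi_l:=\PP[\tau\le t_l]\le\exp(ld^4-\sqrt n)\qquad\text{and}\qquad|(1+t)\bar h_t-1|\le5\gamma\ \text{ for }t\le t_l .
\]
This holds for $l=0$. Since $l=O(d^3)$, the quantity $\pi_l$ stays negligible after multiplication by any fixed power of $N$. Steps 1 and 2 prove the assertions of the proposition for $l$. Steps 3 and 4 bound $\pi_{l+1}$.

\medskip\noindent\textbf{Step 1: degrees.}
Fix $x$ and $t\le t_{l+1}$, and let $F=(1+t)h_t(x)$. Then $\nabla_yF=0$ for $y\in\cN(x)$, and $|\nabla_yF|=W_2^x(x,y)$ otherwise. On $\{\tau\ge t\}$, the bounds \eqref{eq:lens}--\eqref{eq:walk} give
\[
|\nabla_yF|\le3\theta,\qquad\|\nabla F\|^2_{2,t}\le W_4^x(x,x)\le16\Delta^{-1/2},\qquad\|\nabla F\|_{1,t}\le4 .
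\]
So Proposition~\ref{prop:conc} applies, with $\PP[\tau<t]\le\pi_l$. As $0\le F\le D$, the mean and the median of $F$ differ by at most $\eta/9$.

The function $h_t(x)$ is non-increasing in $t$. The function $\bar h_t$ is $1$-Lipschitz, because each vertex leaves $U^x_t$ at rate at most $1$. A union bound over $x$ and over times spaced by at most $\eta/(10D)$ therefore gives
\begin{equation}\label{eq:Omega}
\PP[\Omega_l^c]\le N^6(\pi_l+2^{-n}).
\end{equation}

\medskip\noindent\textbf{Step 2: survival probabilities.}
Let $R(t)=\int_0^t\bar h_u\,du$. By the induction hypothesis and the monotonicity of $\bar h$, we have $e^{R(t)}/(1+t)\in[1/2,2]$ for $t\le t_{l+1}$.

Let $v_i$ be the minimum of $u_i$ and the time of the first ring in $\cN(z_i)$. These times are independent. Apply Lemma~\ref{lem:avoid} with
\[
Z=\cN(x)\cup\bigcup_i\cN(z_i),\qquad A_u=\bigcup_{i:\,u<v_i}B(z_i).
\]
For $u<v_i$ we have $g_u(z_i)=h_u(z_i)$. On $\Omega_l$, the bounds \eqref{eq:lens} and \eqref{eq:h} then give
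\[
\frac{|U_u\cap A_u|}D\ge\sum_{i:\,u<v_i}\Bigl(\bar h_u-\frac{\eta+3n\theta}{1+u}\Bigr).
\]
Hence the left side of \eqref{eq:upper} is at most $\prod_ie^{O(d\eta)}\E e^{-R(v_i)}$. Moreover
\[
\E e^{-R(v_i)}\le e^{-R(u_i)}+\frac\nu D\int_0^{u_i}e^{-R(v)}dv\le(1+\Delta^{-1/2})e^{-R(u_i)},
\]
since $e^{-R(u_i)}\ge\Delta/(2D)$. So the left side of \eqref{eq:upper} is at most $\prod_i(1+\gamma)e^{-R(u_i)}$.

For the lower bound, consider the martingale
\[
\one\{z_1,\dots,z_k\in U_t\}\exp\Bigl(\frac1D\int_0^t|U_u\cap B(\{z_1,\dots,z_k\})|\,du\Bigr),
\]
stopped when \eqref{eq:h} first fails. Its mean is $1$, and its exponent is at most $kR(t)+k\eta\log D$. So the left side of \eqref{eq:lower} is at least $((1-\gamma)e^{-R(t)})^k-\PP[\Omega_l^c]$.

Take $k=1$ in these two bounds and average over $z_1\in B(x)$. We find that $(e^{R})'=\bar h\,e^{R}$ lies within $2\gamma$ of $1$ on $[0,t_{l+1}]$. Thus $|e^{R(t)}/(1+t)-1|\le2\gamma$. The estimate on $\bar h_t$, \eqref{eq:upper} and \eqref{eq:lower} follow.

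\medskip\noindent\textbf{Step 3: conditions (R1) and (R2) at $t=t_{l+1}$.}
We use high moments, as in \cite{JOR}. Let $Y$ be the left side of (R1). The set it counts contains at least $((Y-n\nu^2)^+)^n$ ordered $n$-tuples of pairwise separated vertices. By \eqref{eq:upper}, the expected number of such tuples on $\Omega_l$ is at most $((1+4\gamma)\omega(y,z)D_t)^n$. By Markov's inequality, a given instance of (R1) fails on $\Omega_l$ with probability at most $\exp(-n/(2d^2))$.

For (R2) we show the following for any fixed $i\ge1$ and $j\ge3$. Given $x,y,z$ and the times, the bound
\begin{equation}\label{eq:ij}
W^x_{i^2j}(y,z)\le e^{o(d)}(Dp_j+\Delta^{-i})
\end{equation}
fails on $\Omega_l$ with probability at most $\exp(-n/d)$. The choice $(i,j)=(1,3)$ and the choice made in \eqref{eq:beta} give the two parts of (R2).

Put $k=ij-1$. Let $W^\circ$ be the contribution to $W^x_{k+1}(y',z')$ of the walks whose $k$ interior vertices are pairwise separated. Expand $\E[(W^\circ)^{\lfloor n/k\rfloor};\Omega_l]$ as a sum over sequences of such walks in $G$. Call an interior vertex \emph{fresh} if it is separated from all interior vertices of the earlier walks, and \emph{old} otherwise. The fresh vertices are pairwise separated. Apply \eqref{eq:upper} to them, and drop the conditions on the old ones. Each fresh vertex then has weight at most $2/D$. Each old vertex has weight at most $1/\Delta$ and at most $n\nu^2$ possible values.

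Now sum over one walk, given the earlier walks and the set of its old positions. If at least $i$ positions are old, the sum is at most $2^k(n\nu^2/\Delta)^i$. Otherwise some $j-1$ consecutive positions are fresh. Given the two vertices that enclose them, they contribute at most $2^{j-1}Dp_j$. The other positions, summed inward from the two ends, contribute at most $2$ each. So each walk contributes at most $4^k(Dp_j+(n\nu^2/\Delta)^i)$ in total. By Markov's inequality, $W^\circ$ exceeds twice this quantity on $\Omega_l$ with probability at most $2^{-\lfloor n/k\rfloor}$. Take a union bound over $y'$, $z'$ and the grid times.

Next consider a walk counted by $W^x_{i^2j}(y,z)$. Call an interior vertex a \emph{repeat} if it is not separated from some earlier interior vertex. By \eqref{eq:deg}, the walks with at least $i$ repeats have total weight $O((\nu^2/\Delta)^i)$. Any other walk has $k$ consecutive interior vertices that are not repeats, because $i^2j-1=ik+i-1$. These vertices are pairwise separated. Summing over the other vertices inward from the two ends, we bound the total weight of such walks by $O(\max W^\circ)$. This proves \eqref{eq:ij}.

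\medskip\noindent\textbf{Step 4: condition (R3) at $t=t_{l+1}$, in case (ii).}
Let $H=H_t$ and $F=\max\{\kappa/4,-\lambda_{\min}(H)\}$. We check the hypotheses of Proposition~\ref{prop:conc}, working on $\{\tau\ge t\}$, where $\|H\|\le2$. Always $\nabla_yF\le0$, with equality if $F=\kappa/4$.

If $F>\kappa/4$, take a unit vector $v$ with $Hv=-Fv$, and put $w_y=\sum_{z\in B(y)}v(z)^2$. The vector $v'=v\one_{V\setminus B(y)}$ has norm at most $1$ and satisfies $\langle v',Hv'\rangle\le-F+6w_y$. Hence $|\nabla_yF|\le6w_y$. Let $\Pi$ be the coordinate projection onto $U_t\cap B(y)$. Bounding the norm of a nonnegative symmetric matrix by its largest row sum,
\[
F^2w_y=\|\Pi Hv\|^2\le\|\Pi H^2\Pi\|\le\max_zW_3^y(z,y)\le8\Delta^{-1/2}.
\]
Also $\|w\|_{1,t}\le2$ by \eqref{eq:deg}. So Proposition~\ref{prop:conc} applies, and it remains to show that the median of $F$ is $\kappa/4$.

By (A3) there is an even $k$ of order $\log d$ with $\tr P^k\le2/c$. Let $2k\le b=O(\log d)$, and expand $\tr H^b$ over closed walks in $U_t$. If two vertices of such a walk are not separated, they cut it into two arcs, one of length at least $k\ge K$. On $\Omega_l$, by \eqref{eq:beta}, \eqref{eq:deg} and \eqref{eq:walk}, these walks contribute at most
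\[
b^2\,|U_t|\,\nu^2\,2^b\beta D_t^{-2}\le2b^2\nu^22^b\frac{\beta N}{D\,D_t}\le\Delta^{-1/3}.
\]
At time $0$, the same estimate bounds the corresponding part of $\tr P^b$. For the remaining walks we use \eqref{eq:upper} and \eqref{eq:lower}. This gives $\E[\tr H^b;\Omega_l]=\tr P^b+O(b\gamma)$.

Let $Q(\lambda)=\lambda^{2k}(1-\lambda)^{2k'}$ with $k'=\lceil32\kappa^{-2}\rceil k$. The absolute values of its coefficients sum to $d^{O(1)}$. On the spectrum of $P$, which lies in $[-o(1),1]$, we have $|\lambda|(1-\lambda)^{2k'/k}\le\kappa^2/64$. Therefore
\[
\E[\tr Q(H);\Omega_l]\le(2/c)(\kappa^2/64)^k+d^{O(1)}\gamma .
\]
The polynomial $Q$ is nonnegative, and $F>\kappa/4$ implies $\tr Q(H)\ge(\kappa^2/16)^k=d^{-O(1)}$. Hence $\PP[F>\kappa/4]\to0$, and the median is $\kappa/4$. So (R3) fails with probability at most $2^{1-n}+24N^2\pi_l$.

\medskip
Combining Steps 3 and 4 with \eqref{eq:Omega}, we get $\pi_{l+1}\le2N^6(\pi_l+e^{-\sqrt n})$. Since $N\le e^{d^3}$, this completes the induction.
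\end{proof}

From now on write $\Omega=\Omega_{M-1}$. For $u\le T$, the ratio $|U_u|/N$ is the average of $g_u(x)\le h_u(x)$ over $x$. It is thus at most $(1+6\gamma)/(1+u)$ on $\Omega$. By \eqref{eq:lower} its mean is at least $(1-5\gamma)/(1+u)$. Hence
\begin{equation}\label{eq:U}
\E\bigl|(1+u)|U_u|/N-1\bigr|=O(\gamma)\qquad(u\le T).
\end{equation}
The martingale $|X_t|-D^{-1}\int_0^t|U_u|\,du$ has variance $\E|X_t|=O(dN/D)$. With \eqref{eq:param} this gives
\begin{equation}\label{eq:early}
\E\Bigl|\frac DN|X_t|-\log(1+t)\Bigr|=O(d\gamma)\qquad(t\le T),
\end{equation}
which proves Theorem~\ref{thm:main} for $t\le T$.

\subsection{Exceptional vertices}

Call $x\in U_T$ \emph{exceptional} if some other vertex of $X_T\cup U_T$ is not separated from it. If $x\in U_T$ is not exceptional, then $U^x_T=U_T$.

\begin{lemma}\label{lem:exc}
For every $x$, we have $\PP[x\text{ is exceptional}]\le\Delta^{-40}/D$.
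\end{lemma}

\begin{proof}
Let $Z_0=\{x\}$ and $Z_{k+1}=\bigcup_{y\in Z_k}\cN(y)$. Fix an integer $L$, independent of $d$, with $\Delta^L\ge D^4$, and put $Z=Z_{L+2}$. Then $|Z|=e^{o(d)}$. The probability of at least $L$ rings in $Z$ before time $T$ is at most $(|Z|/\Delta)^L\le D^{-3}$. Outside this event there is $k\in\{2,\dots,L+1\}$ such that no clock in $Z_{k+1}\setminus Z_k$ rings before $T$.

Suppose in addition that $\Omega$ holds and that $x$ is exceptional. Let $u\le u'$ be the first two activation times in $Z_k$, each replaced by $T$ if it does not occur before $T$. If $u<T$, let $w$ be the vertex activated at time $u$. If $u=T$, choose $w\in U_T\cap Z_2\setminus\{x\}$. In both cases $w\ne x$. No vertex of $B(x)\cup B(w)$ is activated before $u$, and no vertex of $B(x)$ is activated before $u'$.

Before time $u$, neither $\cN(x)$ nor $\cN(w)$ contains an active vertex. Before time $u'$, the only possible active vertex in $\cN(x)$ is $w$. By \eqref{eq:lens}, \eqref{eq:h} and $\omega(x,w)\le1-c$,
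\[
\frac{|U_v\cap(B(x)\cup B(w))|}D\ge\frac{1+c/2}{1+v}\quad(v<u),\qquad g_v(x)\ge\frac{c/2}{1+v}\quad(u\le v<u').
\]
Given the clocks in $Z$, Lemma~\ref{lem:avoid} bounds the probability of each possible triple $(w,u,u')$ by $2(1+u)^{-1}(1+u')^{-c/2}$. Each of $u,u'$ is either $T$ or a ring time in $Z$, and these rings occur at rate $|Z|/D\le|Z|/(1+T)$. The expected sum over all triples is therefore at most $e^{o(d)}(1+T)^{-1-c/2}$. By \eqref{eq:param} this is at most $e^{o(d)}\Delta^{-48}/D$.
\end{proof}

\subsection{The truncated tree equations}

Put $\ell=\log(1+\Delta)$ and $\alpha=2\ell/\Delta$. Given $U\subset V$, consider the following system, indexed by $y\in U$ and $x\in B(y)\setminus\{y\}$:
\begin{equation}\label{eq:tree}
a_{yx}(0)=0,\qquad a_{yx}'(s)=\min\Bigl\{\prod_{z\in U\cap B(y)\setminus\{x,y\}}(1-a_{zy}(s)),\ \frac2{1+\Delta s}\Bigr\},\qquad s\in[0,1].
\end{equation}
It has a unique solution, and $0\le a_{yx}\le\alpha$. Without the minimum, these are the equations of the parking process on a tree. The minimum gives us a bound on gradients in advance.

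\begin{lemma}\label{lem:tree}
There is an $\cF_T$-measurable event $\Omega^*\subset\Omega$, whose complement has negligible probability, on which the following holds. The solution of \eqref{eq:tree} for $U=U_T$ satisfies
\[
\prod_{z\in U_T\cap B(y)\setminus\{y\}}(1-a_{zy}(s))=\frac{1+O(\gamma)}{1+\Delta s}
\]
for every non-exceptional $y\in U_T$ and every $s\in[0,1]$. The same holds with any three or fewer factors omitted.
\end{lemma}

\begin{proof}
Let $F_x(s)=\sum_{y\in U\cap B(x)\setminus\{x\}}a_{yx}(s)$, computed with $U=U^x_T$. This is a function of $X_T$. Adding $w\in\cN(x)$ to $X_T$ does not change it. Adding any other $w\in U_T$ replaces $U$ by $U\setminus B(w)$. Let $e_{yz}(s)$ be the resulting absolute change of $a_{yz}(s)$, the new value being $0$ if $y\in B(w)$.

The function $v\mapsto\min\{e^{-v},C\}$ is $C$-Lipschitz, and $a\mapsto-\log(1-a)$ is $\frac32$-Lipschitz on $[0,\alpha]$. Hence
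\[
e_{yz}(s)\le\alpha\one_{B(w)}(y)+\int_0^s\frac3{1+\Delta s'}\sum_{z'\in U\cap B(y)\setminus\{y\}}e_{z'y}(s')\,ds' .
\]
Iterating, and taking all times equal to $T$ in $W$, we get
\[
|\nabla_wF_x(s)|\le2\ell\sum_{k\ge0}\frac{(3\ell)^k}{k!}W^x_{k+2}(x,w).
\]
On $\{\tau\ge T\}$ we have $\|W_k^x(x,\cdot)\|_{1,T}\le2^k$ and $\|W^x_k(x,\cdot)\|_{2,T}^2\le W^x_{2k}(x,x)$. Split the sum at $k=K$, and use \eqref{eq:lens} and \eqref{eq:walk}:
\begin{gather*}
|\nabla_wF_x|\le6\ell\theta+d^{O(1)}\Delta^{-1/2}+8\ell e^{6\ell}\beta,\\
\|\nabla F_x\|_{2,T}\le d^{O(1)}\Delta^{-1/4}+8\ell e^{6\ell}\sqrt\beta,\qquad\|\nabla F_x\|_{1,T}\le8\ell e^{6\ell}.
\end{gather*}
Since $\beta\le\Delta^{-20}$, Proposition~\ref{prop:conc} applies. The mean $\bar F(s)$ of $F_x(s)$ does not depend on $x$, and $F_x$ is $D$-Lipschitz in $s$. As in Step 1 above, outside an event of negligible probability we have $|F_x(s)-\bar F(s)|\le\eta$ for all $x$ and $s$. Let $\Omega^*$ be the event that this bound and $\Omega$ hold.

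On $\Omega^*$, for non-exceptional $y$, the product in the statement equals $\exp(-F_y(s)+O(\Delta\alpha^2))$. It is therefore $(1+O(\eta))e^{-\bar F(s)}$, and this remains true if three factors are omitted.

It remains to identify $\bar F$. Fix $x$. By Lemma~\ref{lem:exc}, there is an outcome in $\Omega^*$ for which $X_T\cap\cN(x)=\emptyset$ and $B(x)$ contains no exceptional vertex. For this outcome $|U_T\cap B(x)|=(1+O(\gamma))\Delta$. Summing \eqref{eq:tree} over $y$ gives
\[
F_x'(s)=(1+O(\gamma))\,\Delta\min\Bigl\{e^{-F_x(s)},\frac2{1+\Delta s}\Bigr\}.
\]
As long as the first term attains the minimum, $e^{F_x(s)}=(1+O(\gamma))(1+\Delta s)$. By continuity it attains the minimum on all of $[0,1]$. Hence $e^{\bar F(s)}=(1+O(\gamma))(1+\Delta s)$.
\end{proof}

\subsection{The process after time $T$}

Condition on $\cF_T$, and assume that $\Omega^*$ holds. If $y\in U_T$ first rings after $T$ at time $t$, give it the \emph{label} $1-e^{-(t-T)/D}$. The labels are independent and uniform on $[0,1]$. A vertex of $U_T$ becomes active exactly when none of its neighbors in $U_T$ with a smaller label does.

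\paragraph{Exploration}
The fate of $x\in U_T$ is found as follows. Reveal its label and examine it. To \emph{examine} a vertex $y$, first reveal the labels of its neighbors in $U_T$, except the one from which $y$ was reached. Then examine those with a smaller label than $y$, in increasing order, and stop as soon as one is declared active. Declare $y$ active if none is.

We halt the exploration, and say that it \emph{fails}, when it is about to reveal an exceptional vertex or a vertex already revealed. If it does not fail, it returns the true fate of $x$.

\paragraph{The cover}
Consider the tree of non-backtracking paths from $x$ in the graph induced on $U_T$, and give its nodes independent uniform labels. A node is active if none of its children with a smaller label is active and, unless it is the root, an independent coin succeeds. For a node with label $s$ whose last step goes from $x'$ to $y$, the success probability is
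\[
a'_{yx'}(s)\Big/\prod_{z\in U_T\cap B(y)\setminus\{x',y\}}(1-a_{zy}(s)).
\]
This is well defined, since paths with decreasing labels are almost surely finite.

Let $\tilde a_{yx'}(s)$ be the probability that such a node is active with label at most $s$. Its derivative is the success probability times $\prod_z(1-\tilde a_{zy}(s))$. The functions $a$ solve the same system, so $\tilde a=a$. By Lemma~\ref{lem:tree}, the coin always succeeds when $y$ is not exceptional. The explorations of the graph and of the tree can therefore be coupled so that they agree until failure.

Fix $s\in[0,1]$. Let $\zeta_x$ indicate that the exploration from $x$ does not fail, that it declares $x$ active, and that the label of $x$ is at most $s$. Applying Lemma~\ref{lem:tree} at the root gives
\begin{equation}\label{eq:zeta}
\E[\zeta_x\mid\cF_T]=(1+O(\gamma))\frac{\log(1+\Delta s)}\Delta+O\bigl(\PP[\text{failure from }x\mid\cF_T]\bigr).
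\end{equation}

\paragraph{Probability of failure}
Let $x=y_0,\dots,y_k$ be a path of non-exceptional vertices, with labels $s_0,\dots,s_k$. For the tree exploration to examine this path, we need $s_0>\dots>s_k$. For each $i<k$, we also need that no child of $y_i$ other than $y_{i+1}$ is active with label below $s_{i+1}$. Given the labels on the path, these events are independent, and by Lemma~\ref{lem:tree} the $i$th has probability at most $2/(1+\Delta s_{i+1})$. Integrating over the labels, we see that the path is examined with probability at most $\alpha^k/k!$. By \eqref{eq:deg}, for every $w\in U_T$,
\begin{equation}\label{eq:load}
\sum_{x\in U_T}\PP[\text{the exploration from $x$ tries to reveal }w\mid\cF_T]\le1+\sum_{k\ge0}(2\Delta)^{k+1}\frac{\alpha^k}{k!}\le\Delta^6 .
\end{equation}
With Lemma~\ref{lem:exc}, the expected number of roots whose exploration fails at an exceptional vertex, on $\Omega^*$, is at most $\Delta^{-34}N/D$.

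Suppose instead that, while examining $y$, we meet a vertex $z$ that has already been revealed. The paths that led from $x$ to $y$ and to $z$ share $k_0$ steps, and then have $k_1$ and $k_2$ further steps. With the edge $yz$ they close a cycle of length $k_1+k_2+1\ge3$. Put $k=k_0+k_1+k_2$ and $k_3=(k_2-2)^+$. The $k+1$ vertices involved are distinct and non-exceptional, hence pairwise separated.

The first path has been examined, and so has the second, except possibly for its last step. Repeat the preceding estimate, dropping the condition on the first step of the second branch and omitting that child from the product at the branch point. Given $\cF_T$, this pair of paths occurs with probability at most
\[
\frac{\alpha^{k_0+k_1+k_3}}{(k_0+k_1)!\,k_3!}.
\]
The graph $G$ contains at most $D^k\cdot Dp_3$ pairs of this shape rooted at $x$. If $k<n$, then by \eqref{eq:upper} a pair with separated vertices lies in $U_T$ on $\Omega$ with probability at most $(2\Delta/D)^{k+1}$. The terms with $k<n$ thus contribute at most
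\[
\frac{8\Delta^3}{D}\,\Delta^{-100}\sum_{k_0,k_1,k_2}\frac{(4\ell)^{k_0+k_1+k_3}}{(k_0+k_1)!\,k_3!}\le\frac{\Delta^{-80}}D
\]
to the probability that $\Omega^*$ holds, $x\in U_T$ and such a failure occurs. For $k\ge n$, the set $U_T$ contains at most $(2\Delta)^k$ pairs of each shape, and the factorials make their total contribution smaller than $D^{-2}$. Altogether,
\begin{equation}\label{eq:fail}
\E[\text{number of roots whose exploration fails};\,\Omega^*]\le\Delta^{-30}N/D .
\end{equation}

\paragraph{End of the proof}
Run the explorations from $x$ and from $x'$ on two independent labelings. Form a third labeling, equal to the first on the set revealed from $x$ and to the second elsewhere. It has the same law as the other two. It reproduces both explorations unless their revealed sets meet. So the conditional covariance of $\zeta_x$ and $\zeta_{x'}$ is at most the probability of such a meeting. By \eqref{eq:load},
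\[
\Var\Bigl(\frac DN\sum_{x\in U_T}\zeta_x\Bigm|\cF_T\Bigr)\le\frac{D^2}{N^2}|U_T|\Delta^{12}\le2\Delta^{13}\frac DN\le\Delta^{-80}\quad\text{on }\Omega^*.
\]
Let $t\in(T,\infty]$ and $s=1-e^{-(t-T)/D}$. The difference between $|X_t|-|X_T|$ and $\sum_x\zeta_x$ is at most the number of failures. The complement of $\Omega^*$ has negligible probability. Combining the variance bound with \eqref{eq:U}, \eqref{eq:early}, \eqref{eq:zeta} and \eqref{eq:fail}, we obtain
\[
\E\Bigl|\frac DN|X_t|-\log\bigl((1+T)(1+\Delta s)\bigr)\Bigr|=O(d\gamma).
\]
Finally,
\[
(1+T)(1+\Delta s)=1+T+Ds=(1+O(\Delta^{-1}))\bigl(1+D(1-e^{-t/D})\bigr),
\]
and $d\gamma=o(e^{-\sqrt d/4})$. This proves Theorem~\ref{thm:main}.\qed

\appendix
\section{Combinatorial results}

We check (A1)--(A3) for Examples~\ref{ex:lattice} and~\ref{ex:code}. This proves Corollaries~\ref{cor:lattice} and~\ref{cor:code}. Related estimates on intersections of balls appear in \cite{KLT}.

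\paragraph{Volumes and overlaps}
Define a law $\mu$ on a single coordinate as follows.
\begin{itemize}
\item For $p<\infty$, let $\mu(a)$ be proportional to $e^{-\lambda|a|^p}$ on $\Z$, where $\lambda>0$ is such that $\sum_a\mu(a)|a|^p=r^p$.
\item For $p=\infty$, let $\mu$ be uniform on $\{-r,\dots,r\}$.
\item For codes, let $\mu(0)=1-\delta$ and $\mu(a)=\delta/(q-1)$ for $a\ne0$.
\end{itemize}
Let $h>0$ be the entropy of $\mu$. Every $x\in B(0)$ has $\mu^{\otimes d}(x)\ge e^{-hd-o(d)}$, so $D\le e^{hd+o(d)}$. The matching lower bound is clear for cubes. In the other cases it follows by counting the typical sequences of the law with a slightly smaller $r$ or $\delta$. Hence
\begin{equation}\label{eq:tilt}
D=e^{hd+o(d)},\qquad P(0,x)\le e^{o(d)}\mu^{\otimes d}(x).
\end{equation}
Put $\varphi(a)=\sum_{a'}\sqrt{\mu(a')\mu(a'+a)}$. Then
\[
\omega(0,y)=\sum_x\sqrt{P(0,x)P(y,x)}\le e^{o(d)}\prod_i\varphi(y_i).
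\]
We have $\varphi(0)=1$, $\varphi(a)<1$ for $a\ne0$, and $\sum_a\varphi(a)<\infty$. So $\sum_a\varphi(a)^k\to1$ as $k\to\infty$. For fixed $k$,
\[
|\{y:\omega(0,y)>e^{-bd}\}|\le e^{kbd+o(d)}\Bigl(\sum_a\varphi(a)^k\Bigr)^d .
\]
Choosing $k$ large and then $b$ small gives the second part of (A2).

\paragraph{Lattice packings}
Replace $\Z^d$ by the torus of side $D^2$, so that (A1) holds. Since $B(0)\subset[-rd,rd]^d$, this changes neither the overlaps nor $p_j$ for fixed $j$. The fate of the origin is determined by the paths starting from it along which the first ring times decrease. The probability that such a path has $k=\lceil e^2D\rceil$ steps is at most $D^k/k!\le e^{-D}$. So the jamming constants of the torus and of $\Z^d$ differ by at most $e^{-D}$.

By \eqref{eq:tilt}, $p_j\le e^{o(d)}(\max_a\mu^{*j}(a))^d$ for fixed $j$. Since $\max_a\mu^{*j}(a)\to0$ as $j\to\infty$, (A3)(i) holds.

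Let $y\ne0$, say $y_1\ne0$, and let $x$ be uniform in $B(0)$. By symmetry and Jensen's inequality, $\E|x_1|\le r$. If $x\in B(0)\cap B(ky)$, then $|x_1|\ge k/2$ or $|x_1-ky_1|\ge k/2$. Hence $\omega(0,ky)\le4r/k\le1/2$ for $k=\lceil8r\rceil$. Now $1-\omega$ is the total variation distance between two rows of $P$. The triangle inequality gives $1-\omega(0,y)\ge1/(2k)$, which completes (A2).

\paragraph{Codes}
Assumption (A1) follows from \eqref{eq:tilt}. Let $x$ be uniform in $B(0)$, and let $|x|$ be its Hamming weight. Then $r-|x|$ converges in law to a geometric variable with ratio $\varrho=\delta/((q-1)(1-\delta))<1$. Put $\chi=1-\delta q/(q-1)>0$.

Let $y$ have weight $w\ge1$. Given $|x|=r$, the variable $|x+y|-|x|$ is at most $w$ and has mean $(\chi+o(1))w$. It is thus positive with probability at least $\chi+o(1)$. So $1-\omega(0,y)\ge(1-\varrho)\chi+o(1)$, which completes (A2).

A character supported on $w$ coordinates is an eigenfunction of $P$, with eigenvalue
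\[
\lambda_w=\E\bigl[(-1/(q-1))^{S_w}\bigr],
\]
where $S_w$ counts the nonzero entries among $x_1,\dots,x_w$. Put $w'=w$ if $q\ge3$, and $w'=\min\{w,d-w\}$ if $q=2$. We claim that
\begin{equation}\label{eq:eig}
|\lambda_w|\le e^{-bw'}\quad\text{for some constant }b>0 .
\end{equation}
Outside an event of exponentially small probability, $\delta d/2\le|x|\le r$. Given such a weight, reveal a small constant fraction of the coordinates one at a time. Each is then zero with conditional probability bounded away from $0$ and $1$. For $q\ge3$, the claim follows from $|\lambda_w|\le\E2^{-S_w}$. For $q=2$, pair $w'$ coordinates of the support with $w'$ coordinates outside it. Swapping the entries of the first pair that disagrees preserves the law of $x$ and changes the sign of $(-1)^{S_w}$. So $|\lambda_w|$ is at most the probability that all the pairs agree, and \eqref{eq:eig} follows.

From \eqref{eq:eig} we get $\tr P^{2j}\le2(1+qe^{-2bj})^d$, which is the trace bound in (A3)(ii). For fixed $w$, we have $\lambda_w\to\chi^w>0$. If $q=2$, then also
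\[
\lambda_{d-w}=\E(-1)^{|x|+S_w}=(-1)^r\,\frac{1-\varrho}{1+\varrho}\,\chi^w+o(1).
\]
Together with \eqref{eq:eig}, this gives $\lambda_{\min}(P)\ge-o(1)$ when $q\ge3$ or $r$ is even. So (A3)(ii) holds in these cases.

Finally, suppose that $q=2$ and $13h<\log2$. Then $p_{2j}=2^{-d}\tr P^{2j}\le D^{-13}$ for a large fixed $j$, so (A3)(i) holds.

\end{document}
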